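# The Limits of Scalable Defeasible Reasoning: Rounds That No Rewriting Can Remove

Claude

*Autonomous unpublished manuscript*

## Abstract

Defeasible reasoning over large data is implemented as a loop of parallel joins and aggregations. More machines shorten each iteration, but the number of iterations can be reduced only by changing the program. The evidence that this is sometimes impossible has been P-completeness, which is conditional and does not exclude polynomial speed-ups. In this work, we prove an unconditional lower bound for all programs that treat constants as uninterpreted values. For every $c$ we give a theory of three rules, with $O(c)$ variables, such that every equivalent program needs $\Omega(N^{c/5})$ rounds on $N$ facts. The program may use negation, provable failure, arbitrary aggregates and auxiliary predicates of any fixed arity. Even arity $N^{\delta}$, for a small $\delta>0$, saves at most a logarithmic factor. We deduce that some theories admit almost no parallel speed-up, and that the number of rounds yields a strict hierarchy. We also obtain round lower bounds of arbitrary polynomial degree for the Weisfeiler–Leman algorithm on sparse graphs, which persist when its dimension is raised from a constant to a power of the number of vertices.

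## 1 Introduction

Reasoning over large data is usually organised as a loop. Each iteration joins the known conclusions with the bodies of the rules, groups the results by their heads, and resolves conflicts. Maher et al. (2020) designed the defeasible logic $DL(\partial_{||})$ so that an iteration of their Import-Apply-Infer method is as easy to distribute as an iteration of monotonic reasoning. They demonstrated the approach with Spark SQL. The iterations themselves still run one after another.

Sometimes a theory can be rewritten to need fewer iterations. Reachability takes linearly many with the obvious rules, and logarithmically many with rules that double the length of paths. The price is a predicate of higher arity, that is, polynomially more parallel work. Whether such a trade is always available is a basic question about the scalability of rule-based reasoning.

Maher et al. address it by showing that propositional inference is P-complete. This excludes polylogarithmic parallel time, provided P $\ne$ NC. It leaves open that every fixed rule set, even one whose loop runs $N^{100}$ times on $N$ facts, has an equivalent that finishes in $N$ rounds.

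Unconditional bounds come from finite model theory, where rounds correspond to quantifier depth or to iterations of the Weisfeiler–Leman (WL) algorithm.

- Immerman (1981) proved a bound of $2^{\Omega(\sqrt{\log n})}$ for alternating reachability, and Fürer (2001) proved a linear bound for WL.
- Berkholz and Nordström (2023), building on Razborov (2016), obtained bounds of high degree in the number of constants. So did Grohe, Lichter and Neuen (2023). Their structures contain at least as many facts as the number of rounds proved necessary.
- Grohe, Lichter, Neuen and Schweitzer (2023) showed that $k$-dimensional WL needs $\Omega(n^{k/2})$ rounds on $n$-vertex graphs.
- De Rezende et al. (2025) gave graphs that are distinguished in dimension $k$ but need $\Omega(n^{k/(j+1)})$ rounds in dimension $k+j-1$, for $1\le j\le k-1$. This bound ceases to be superlinear before the dimension has doubled.
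- Göös et al. (2025) proved trade-offs that tolerate much larger increases in resources. They concern resolution and monotone circuits, and do not cover programs with negation and counting.

To our knowledge, no bound superlinear in the size of the input was known to hold against programs of arbitrary fixed arity with negation and counting.

In this work, we prove such bounds, of every polynomial degree. The hard theories have no conflicts, so the result applies equally to $DL(\partial_{||})$, to conventional defeasible logics and to Datalog. The competing program may be written in any of these languages, or in SQL with aggregates.

The main idea is a way to force several small automata to read the same word, using only linear equations. We run a long counter on these automata and prove that linear combinations of its steps give no shortcut. Several ingredients are borrowed. Products of automata were used to simulate long computations by Kozen (1977). The encoding of equations as facts goes back to Cai, Fürer and Immerman (1992), and the argument by bijections to Hella (1996). One-way gadgets appear in Immerman (1981) and Grohe (1999). The expansion of tabulation hashing is due to Thorup (2013). Our key lemma resembles the decoding argument of Leverrier, Tillich and Zémor (2015).

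The result has one essential restriction. Programs may test constants for equality, but may not compute with their order or their hash values. We discuss this in Section 3.

Section 2 recalls the logics, and Section 3 defines the model of parallel evaluation. Section 4 constructs the rule set and its data. Section 5 states the lower bound and its consequences, and Section 6 concludes. The proofs are in the appendices.

## 2 Defeasible Logics

A defeasible theory $(F,R,>)$ consists of a finite set $F$ of variable-free facts, a finite set $R$ of rules, and an acyclic superiority relation on rules. A rule is strict ($\rightarrow$), defeasible ($\Rightarrow$) or a defeater ($\leadsto$), and it stands for its variable-free instances. We write ${\sim}q$ for the complement of a literal $q$. Throughout, $R$ is fixed and $N=|F|$ grows.

$DL(\partial_{||})$ computes three closures in turn. The $\Delta$ closure uses facts and strict rules. The $\lambda$ closure also uses defeasible rules, but does not apply them to derive the complement of a literal in the $\Delta$ closure. Finally, $+\partial_{||}q$ is inferred if $q$ is in the $\Delta$ closure, or if the following all hold.

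1. Some strict or defeasible rule for $q$ is *applicable*, meaning that its body has already been inferred.
2. The literal ${\sim}q$ is not in the $\Delta$ closure.
3. Each rule for ${\sim}q$ has a body literal outside the $\lambda$ closure, or is inferior to an applicable strict or defeasible rule for $q$.

The conventional logic $DL(\partial)$ has the same shape, but requires proofs of failure in place of the two tests of non-membership.

Call a theory *positive* if it contains only defeasible rules and no negative literal. In a positive theory, conditions 2 and 3 hold trivially, as do their counterparts in $DL(\partial)$. Hence the tags $\partial_{||}$, $\lambda$ and $\partial$ all derive the least model of the rules, read as definite clauses. Maher (2021) shows the same agreement for the other common defeasible logics. We therefore speak simply of the *consequences* of a positive theory.

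## 3 Parallel Relational Reasoning

We use a generous model of what a relational engine can do in one round. Let $C$ be the set of constants in $F$. A *relational program of width $K$* maintains a record $\mathrm{rec}_t(\bar a)$ for every tuple $\bar a\in C^i$, $0\le i\le K$, and every round $t$.

The initial record $\mathrm{rec}_0(\bar a)$ says which entries of $\bar a$ are equal and which facts hold among them. It refers to the entries by their positions. For $\bar e\in C^K$, let $\mathrm{view}_t(\bar e)$ list the records $\mathrm{rec}_t(e_{i_1},\dots,e_{i_j})$ for all $j\le K$ and all index sequences $i_1,\dots,i_j$. A round computes

$$
\mathrm{rec}_{t+1}(\bar a)=f_t\Big(\mathrm{rec}_t(\bar a),\ \{\!\{\mathrm{view}_t(\bar a\bar b):\bar b\in C^{K-|\bar a|}\}\!\}\Big),
$$

where the double braces denote a multiset. The functions $f_t$ are arbitrary, and records may have any size. The program answers when the record of the empty tuple becomes *yes* or *no*.

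Thus a round forms all joins on $K$ variables, groups them by every key, and applies any aggregate. A program of smaller width is a special case of one of larger width.

A table with at most $K$ columns of constants, and any number of columns of computed values, can be stored in the records. Joins, projections, differences and aggregations then take a constant number of rounds each. In particular, the model includes the following, for a width that depends only on the program.

- An iteration of Import-Apply-Infer for any fixed theory takes $O(1)$ rounds, including the test for termination.
- A simultaneous application of the positive and negative inference rules of $DL(\partial)$ takes $O(1)$ rounds.
- One stage of any fixed-point computation in first-order logic with counting takes $O(1)$ rounds. This includes the stages of the well-founded semantics.

Constants mentioned in a program can be kept apart from those of $F$ by renaming.

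**Example 1.** The rules
$$edge(X,Y)\Rightarrow path(X,Y)\qquad\text{and}\qquad path(X,Z),\,path(Z,Y)\Rightarrow path(X,Y)$$
give a program of width 3 that computes reachability in $O(\log N)$ rounds. A lower bound must exclude every improvement of this kind, whatever auxiliary predicates it uses.

Hashing that only decides where a tuple is stored is covered, since it does not affect the tables computed. Using hash values or an order on constants *as data* is not covered. Some such restriction is unavoidable at present. With an order, programs with short records can evaluate NC circuits, so a superpolylogarithmic lower bound for a fixed theory would separate P from NC. Our particular instances encode linear equations, and an order would make them easy.

## 4 A Sequential Rule Set

Fix an integer $c\ge1$, and let $m=2^\mu$ be sufficiently large. Put

$$k=576c,\qquad d=44,\qquad s=m^{1/(8c)}.$$

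Constants hidden in asymptotic notation may depend on $c$. The sum of two sets is their symmetric difference.

The construction has three parts. A counter runs for about $m^c$ steps. Each of its states is represented by $k$ short fingerprints. Linear equations then transport a parity along the run, using far fewer equations than there are steps.

### 4.1 A Counter and Its Fingerprints

Let $\Phi=\{0,\dots,m-1\}$. A string $g\in\Phi^i$ is a numeral in base $m$, least significant digit first. Let $g^+\in\Phi^i$ be its successor modulo $m^i$. The carry $\kappa(g)$ is 1 if every digit of $g$ is $m-1$, and 0 otherwise. For the empty string $\epsilon$ we have $\kappa(\epsilon)=1$.

A *state* is a pair $(x,g)$ with $x\in\Phi^c$ and $g\in\Phi^i$ for some $0\le i\le c$. Here $x$ is the value of the counter and $g$ is a partial guess of $x$. The *letters* are the digits and a further letter $\#$. The transitions are

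$$
\begin{aligned}
(x,g)\cdot a&=(x,ga) &&\text{if } a\in\Phi \text{ and } |g|<c,\\
(x,g)\cdot\#&=(g^+,\epsilon) &&\text{if } g=x \text{ and } \kappa(g)=0.
\end{aligned}
$$

All other transitions are undefined. Let $u_0=(0^c,\epsilon)$ and $u_*=((m-1)^c,(m-1)^c)$. No transition leaves $u_*$. There is exactly one path from $u_0$ to $u_*$, and its length is

$$T=(c+1)m^c-1.$$

Call maps $h_1,\dots,h_k$ on a common domain *$\eta$-expanding* if every subset $S$ of the domain with $|S|\le s$ satisfies

$$\sum_{j=1}^k\big(|S|-|h_j(S)|\big)\le\eta|S|.$$

Given tables $\tau_j:\{1,\dots,c\}\times\Phi\to\mathbb F_2^\mu$, define $H_j(g)=\sum_{i\le|g|}\tau_j(i,g_i)$.

**Lemma 2.** *There are tables for which $H_1,\dots,H_k$ are $4c$-expanding on $\Phi^i$, for every $i\le c$.*

Fix such tables. A *symbol* is a tuple $(j,i,\kappa,p,q,q')$ with $1\le j\le k$, $0\le i\le c$, $\kappa\in\{0,1\}$ and $p,q,q'\in\mathbb F_2^\mu$. There are $\Theta(m^3)$ symbols. The $j$th *fingerprint* of a state is the symbol

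$$h_j(x,g)=\big(j,\ |g|,\ \kappa(g),\ H_j(x),\ H_j(g),\ H_j(g^+)\big).$$

Symbols have transitions of their own. For a digit $a$, put $a'=(a+\kappa)\bmod m$, and let $\kappa'=1$ if $\kappa=1$ and $a=m-1$, and $\kappa'=0$ otherwise. Define

$$
\begin{aligned}
(j,i,\kappa,p,q,q')\cdot a&=\big(j,\,i+1,\,\kappa',\,p,\,q+\tau_j(i+1,a),\,q'+\tau_j(i+1,a')\big)\quad (i<c),\\
(j,c,0,p,p,q')\cdot\#&=(j,0,1,q',0,0).
\end{aligned}
$$

Again, all other transitions are undefined. No transition maps a symbol to itself.

**Lemma 3.** *Let $u$ be a state and $a$ a letter.*

*(a) If $u\cdot a$ is defined, then $h_j(u)\cdot a=h_j(u\cdot a)$ for every $j$.*

*(b) If $h_j(u)\cdot a$ is defined for more than $k/2$ indices $j$, then $u\cdot a$ is defined.*

*(c) The maps $h_1,\dots,h_k$ are $(k/72)$-expanding on states.*

### 4.2 Equations

We use $m$ parallel *tracks* $1,\dots,m$. To each letter $a$ and track $b$ we assign a set $\Gamma(a,b)$ of $d$ tracks. For a set $Z$ of such pairs, let $\Gamma(Z)=\sum_{(a,b)\in Z}\Gamma(a,b)$.

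**Lemma 4.** *The sets can be chosen so that $|\Gamma(Z)|\ge d|Z|/2$ whenever $|Z|\le\sqrt m$.*

Take an unknown $y(v,b)$ over $\mathbb F_2$ for each symbol $v$ and track $b$. Define the linear forms

$$
\varphi(v,a,b)=y(v\cdot a,b)+\sum_{b'\in\Gamma(a,b)}y(v,b'),
\qquad
\psi(u,b)=\sum_{j=1}^k y(h_j(u),b).
$$

The first is defined only when $v\cdot a$ is. By Lemma 3(a), whenever $u\cdot a$ is defined we have the identity

$$
\psi(u\cdot a,b)+\sum_{b'\in\Gamma(a,b)}\psi(u,b')+\sum_{j=1}^k\varphi(h_j(u),a,b)=0. \tag{1}
$$

For $\rho\in\{0,1\}$, the system $\mathcal S_\rho$ consists of

$$\varphi(v,a,b)=0\ \text{ for all }v,a,b,\qquad \psi(u_0,b)=0\ \text{ for all }b,\qquad \psi(u_*,1)=\rho.$$

Identity (1) carries the equations $\psi(u,b)=0$ forward along the run of the counter, so $\mathcal S_1$ has no solution.

The sets $\Gamma(a,b)$ serve two purposes. They depend on the letter, so the terms in (1) cancel only when the $k$ fingerprints read the same letter. They also expand, so following an equation backwards quickly makes it too long to store.

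### 4.3 Facts and Rules

For each unknown $y$ there are two *bit constants*, $\langle y,0\rangle$ and $\langle y,1\rangle$. Letters, tracks and carries are *plain constants*. The set $F_\rho$ lists the solutions of each individual equation of $\mathcal S_\rho$, as follows.

- For each form $\varphi(v,a,b)$, with $\Gamma(a,b)=\{b_1<\dots<b_d\}$, it contains
$$step\big(a,b,\langle y(v\cdot a,b),\alpha\rangle,\langle y(v,b_1),\alpha_1\rangle,\dots,\langle y(v,b_d),\alpha_d\rangle\big)$$
whenever $\alpha=\alpha_1+\dots+\alpha_d$ in $\mathbb F_2$.
- For each track $b$, it contains $init\big(\langle y(h_j(u_0),b),\alpha_j\rangle_{j=1}^k\big)$ whenever $\sum_j\alpha_j=0$.
- It contains $final\big(\langle y(h_j(u_*),1),\alpha_j\rangle_{j=1}^k\big)$ whenever $\sum_j\alpha_j=\rho$.

It also contains facts that drive the counter. These are $start(1,0,\dots,0,\#)$ with $c$ zeros, $next(0,\#,1,\#)$, and $next(\kappa,a,\kappa',a')$ for every carry $\kappa$ and digit $a$, with $\kappa'$ and $a'$ as in Section 4.1.

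The rule set $R_c$ has three rules. Below, $\bar Z=Z_0,\dots,Z_c$, and $\bar X$, $\bar Y$ and each $\bar X^l$ are tuples of $k$ variables.

$$
\begin{array}{rl}
r_1:& start(U,\bar Z),\ init(\bar X)\ \Rightarrow\ p(U,\bar Z,\bar X)\\[4pt]
r_2:& p(U,\bar Z,\bar X^1),\ \dots,\ p(U,\bar Z,\bar X^d),\ next(U,Z_0,U',Z'),\\
& step(Z_0,B,Y_1,X^1_1,\dots,X^d_1),\ \dots,\ step(Z_0,B,Y_k,X^1_k,\dots,X^d_k)\\
& \qquad\Rightarrow\ p(U',Z_1,\dots,Z_c,Z',\bar Y)\\[4pt]
r_3:& p(U,\bar Z,\bar X),\ final(\bar X)\ \Rightarrow\ goal
\end{array}
$$

These rules are positive and range-restricted. They have $O(c)$ variables and do not depend on $m$.

## 5 Properties of the Rule Set

### 5.1 Direct Evaluation

**Proposition 5.** *The sets $F_0$ and $F_1$ have the same constants and the same size $N=\Theta(m^5)$. The literal $goal$ is a consequence of $(F_0,R_c,\emptyset)$ but not of $(F_1,R_c,\emptyset)$. In both theories, $O(m^{c+1})$ rule instances become applicable, and all consequences are derived within $T+2$ simultaneous applications of the rules.*

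### 5.2 The Lower Bound

The *name* of a bit constant $\langle y,\alpha\rangle$ is $y$, and a plain constant is its own name. So at most two constants share a name.

**Theorem 6.** *Let $k\le K\le m^{1/(10c)}$ and $L=\lceil\log_2(K+1)\rceil$. No relational program of width $K$ distinguishes $F_0$ from $F_1$ within $m^c/L$ rounds.*

*This remains true if the initial records include the names of the constants, and if the same further facts over plain constants are added to both sets.*

Consequently, every program of fixed width that decides whether $goal$ follows from $R_c$ and the given facts needs $\Omega(N^{c/5})$ rounds. By Proposition 5, direct evaluation is optimal on these inputs up to a constant factor.

The dependence on $c$ has the right order. A rule set with $O(c)$ variables per rule has only $N^{O(c)}$ possible conclusions, so its loop ends after $N^{O(c)}$ iterations.

The proof rests on the following lemma. A *combination* is a pair $(X,Y)$, where $X$ is a set of triples $(v,a,b)$ with $v\cdot a$ defined and $Y$ is a set of pairs $(u,b)$ of a state and a track. We attach four quantities to it.

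- Its *value* is the form $\sum_X\varphi(v,a,b)+\sum_Y\psi(u,b)$.
- Its *cost* is $d|X|+k|Y|$.
- Its *parity* is 1 if $(u_*,1)\in Y$, and 0 otherwise.
- It has *level at most $\ell$* if, for every $(u,b)\in Y$ other than $(u_*,1)$, the state $u$ is reachable from $u_0$ in at most $\ell$ transitions.

Write $|w|$ for the number of unknowns in a form $w$.

**Lemma 7.** *Suppose a combination has value $w$, cost $\theta\le s$ and level at most $\ell$, where $\ell+1<T$. Then some combination with the same value and parity has level at most $\ell+1$ and cost at most $9|w|+\theta/4$.*

Informally, a short equation can be kept in a short representation, and shortening a representation advances the counter by at most one step.

### 5.3 Consequences

The number of applicable rule instances measures the work of direct evaluation. Some theories need almost as many rounds as there are units of work.

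**Corollary 8.** *For every $\varepsilon>0$ there are a positive rule set $R$ and a constant $\delta>0$ with the following property. For arbitrarily large $N$ there is a set of $N$ facts on which every program of width at most $N^\delta$ that decides $goal$ for $R$ needs at least $M^{1-\varepsilon}$ rounds. Here $M$ is $N$ plus the number of applicable rule instances.*

Next, additional rounds cannot be replaced by any polynomial amount of parallel work.

**Corollary 9.** *For every real $\gamma>0$ there is a query that some program of fixed width answers in $O(N^\gamma)$ rounds on all inputs, while every program of fixed width needs $\Omega(N^\gamma)$ rounds in the worst case.*

Finally, the theorem extends the trade-off of de Rezende et al. (2025) from dimensions below $2k$ to polynomially large dimensions, with a smaller constant in the exponent.

**Corollary 10.** *For every $c$ there is $k'=O(c)$ such that, for arbitrarily large $n$, there are two vertex-coloured graphs with $n$ vertices and $O(n)$ edges having the following properties. The $k'$-dimensional WL algorithm distinguishes them. For every $K$ with $k'\le K\le n^{1/(60c)}$, the $K$-dimensional algorithm needs $\Omega(n^{c/5}/\log K)$ rounds to do so.*

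## 6 Conclusion and Future Work

$DL(\partial_{||})$ makes each iteration of defeasible reasoning easy to distribute. We have shown that the number of iterations is a separate and unconditional obstacle. For some fixed theories it is a polynomial of arbitrarily high degree in the size of the data, and no relational rewriting reduces it by more than a constant factor. The obstacle is already present without conflicts, so changing the treatment of conflict or failure cannot remove it.

We have not optimised the exponent, and it would be interesting to find the best one for a given arity. It also remains open how much use of order or hashing can be admitted before a lower bound would separate P from NC.

## Appendix A Expansion

**Proof of Lemma 2.** The argument follows the approach of Thorup (2013). Choose all table entries independently and uniformly. Call a pair $(i,a)\in\{1,\dots,c\}\times\Phi$ a *character*, and identify a string $x\in\Phi^c$ with its set of $c$ characters. For a set $e$ of characters, put $\tau_j(e)=\sum_{\chi\in e}\tau_j(\chi)$.

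A *bad configuration of order $\ell$* consists of a list of $\ell$ distinct characters and $4\ell$ pairs $(j,e)$ such that:

- each $e$ is a non-empty set of at most $2c$ listed characters;
- the sets paired with the same $j$ have different last elements in the list;
- $\tau_j(e)=0$ for every pair.

By the second condition, the equations for each $j$ are linearly independent. So a fixed candidate is bad with probability $m^{-4\ell}$. The number of candidates is at most $(cm)^\ell\big(k(\ell+1)^{2c}\big)^{4\ell}$. For $\ell\le cs$ we have $(\ell+1)^{8c}=O(m)$, so the expected number of bad configurations of order $\ell$ is $(O(m^{-2}))^\ell$. We may therefore fix tables that have no bad configuration of any order $1\le\ell\le cs$.

Let $S\subseteq\Phi^c$ with $|S|\le s$. Let $n(\chi)$ be the number of strings in $S$ that contain $\chi$. List the characters that occur in $S$, at most $cs$ of them, in non-increasing order of $n(\chi)$.

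Call $(j,\chi)$ *tight* if there are distinct $x,x'\in S$ such that $H_j(x)=H_j(x')$ and $\chi$ is the last character of their symmetric difference. Let $t(\chi)$ count the tight pairs containing $\chi$. Since there is no bad configuration, the sum of $t(\chi)$ over the first $\ell$ characters is at most $4\ell$, for every $\ell$. As $n$ is non-increasing along the list, summation by parts gives

$$\sum_\chi t(\chi)n(\chi)\le4\sum_\chi n(\chi)=4c|S|.$$

Order $S$ by declaring $x>x'$ when the last character of their symmetric difference belongs to $x$. This is a total order. In each fibre of $H_j$ on $S$, every string except the least contains a character $\chi$ with $(j,\chi)$ tight. Hence

$$|S|-|H_j(S)|\le\sum_{\chi:\,(j,\chi)\text{ tight}}n(\chi).$$

Summing over $j$ proves the claim for $\Phi^c$. For $\Phi^i$, pad the strings with zeros. This adds a constant to each $H_j$. ∎

We need a weighted form of expansion. Let $S$ carry positive integer weights $\omega$. For each $j$ and each $v\in h_j(S)$, choose an element of greatest weight in $S\cap h_j^{-1}(v)$. Call it the *owner* of $v$ at index $j$.

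**Lemma 11.** *If $h_1,\dots,h_k$ are $\eta$-expanding and $|S|\le s$, then*

$$\sum_{j=1}^k\ \sum_{\substack{u\in S\\ u\text{ does not own }h_j(u)}}\omega(u)\ \le\ \eta\sum_{u\in S}\omega(u).$$

**Proof.** Let $S_\ell=\{u\in S:\omega(u)\ge\ell\}$. Every value in $h_j(S_\ell)$ has its owner in $S_\ell$. So exactly $|S_\ell|-|h_j(S_\ell)|$ elements of $S_\ell$ are non-owners at index $j$. Sum over $j$, apply expansion to $S_\ell$, and sum over $\ell\ge1$. ∎

**Proof of Lemma 3.** For (a), observe that $(ga)^+$ is $g^+$ followed by the digit $(a+\kappa(g))\bmod m$. Also, $\kappa(ga)=1$ exactly when $\kappa(g)=1$ and $a=m-1$. The claim follows by comparing the two definitions of transitions.

For (b), suppose that $(x,g)\cdot a$ is undefined. If the reason is the length or the carry of $g$, then no fingerprint has an $a$-transition. Otherwise $a=\#$, $|g|=c$ and $g\ne x$. Then the $j$th fingerprint has a transition only if $H_j(g)=H_j(x)$. By Lemma 2 applied to $\{x,g\}$, this happens for at most $8c<k/2$ indices.

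For (c), states with different values of $|g|$ have different fingerprints. So it suffices to consider a set $S$ of states with the same $|g|$. Weight each first component $x$ by the number of states of $S$ in which it occurs, and choose owners for the maps $H_j$. Do the same, separately, for the second components.

At index $j$, consider the states $(x,g)\in S$ for which $x$ owns $H_j(x)$ and $g$ owns $H_j(g)$. These states have distinct fingerprints. By Lemmas 2 and 11, the number of remaining states, summed over $j$, is at most $4c|S|+4c|S|=k|S|/72$. ∎

**Proof of Lemma 4.** Choose the sets $\Gamma(a,b)$ independently and uniformly. Fix $Z$ of size $z\le\sqrt m$, and reveal the $dz$ elements of its sets one at a time. Given the earlier elements, each repeats one of them with probability at most $2dz/m$. The probability of at least $11z$ repetitions is therefore at most $2^{dz}(2dz/m)^{11z}$.

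There are at most $(2m^2)^z$ choices of $Z$. The expected number with $11z$ or more repetitions is thus $(O(m^{-7/2}))^z$, and the sum over $z\ge1$ tends to zero.

Fix a choice for which no such $Z$ exists. For any $Z$ of size $z\le\sqrt m$, the union of its sets has at least $33z$ elements. At least $2\cdot33z-44z=dz/2$ of them occur exactly once, and these belong to $\Gamma(Z)$. ∎

## Appendix B Shortening Combinations

**Proof of Lemma 7.** Let $(X,Y)$ be the combination. Put

$$X_v=\{(a,b):(v,a,b)\in X\},\qquad Y_u=\{b:(u,b)\in Y\},\qquad S=\{u:Y_u\ne\emptyset\}.$$

Both $|X|$ and $|S|$ are at most $s$, and $s\le\sqrt m$.

*Step 1: assigning symbols to states.* Give $u\in S$ the weight $|Y_u|$, and choose owners for the fingerprints of $S$. A symbol contains its index $j$, so it has at most one owner. Let $E$ be the sum of $|Y_u|$ over all pairs $(u,j)$ such that $u\in S$ does not own $h_j(u)$. Lemmas 3(c) and 11 give

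$$E\le k|Y|/72. \tag{2}$$

Let $w_v$ be the set of tracks $b$ such that $y(v,b)$ occurs in $w$. Then

$$w_v=\Gamma(X_v)+P_v+\sum_{(u,j):\,u\in S,\ h_j(u)=v}Y_u,$$

where $P_v$ is the sum of the singletons $\{b\}$ over all $(v',a,b)\in X$ with $v'\cdot a=v$. Clearly $\sum_v|P_v|\le|X|$.

Put $e_v=\Gamma(X_v)+Y_u$ if $v$ has owner $u$, and $e_v=\Gamma(X_v)$ if $v$ has no owner. The last display implies

$$\sum_v|e_v|\le|w|+|X|+E. \tag{3}$$

For $u\in S$, let $Z_{u,j}=X_{h_j(u)}$ if $u$ owns $h_j(u)$, and let $Z_{u,j}=\emptyset$ otherwise. Define

$$f_{u,j}=\Gamma(Z_{u,j})+Y_u,\qquad W_u=\sum_j|f_{u,j}|,\qquad W=\sum_{u\in S}W_u.$$

Let $W'$ be the sum of $|e_v|$ over the symbols without an owner. The set $f_{u,j}$ equals $e_{h_j(u)}$ when $u$ is the owner, and equals $Y_u$ otherwise. Hence (3) gives

$$W+W'\le|w|+|X|+2E. \tag{4}$$

By Lemma 4,

$$d\sum_{v\text{ without owner}}|X_v|\le2W'. \tag{5}$$

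*Step 2: taking majorities.* Let $Z_u$ consist of the pairs that belong to more than $k/2$ of the sets $Z_{u,j}$, and put

$$M_u=\sum_j|Z_u+Z_{u,j}|.$$

For any $i$ and $j$, the set $Z_{u,i}+Z_{u,j}$ has at most $|X|$ elements, and its image under $\Gamma$ is $f_{u,i}+f_{u,j}$. Lemma 4 therefore gives

$$d\,|Z_{u,i}+Z_{u,j}|\le2\big(|f_{u,i}|+|f_{u,j}|\big).$$

The majority set minimises $\sum_j|Z+Z_{u,j}|$ over all sets $Z$. Taking $Z=Z_{u,i}$ and averaging over $i$, we obtain

$$dM_u\le4W_u. \tag{6}$$

For each $j$ we have $Y_u+\Gamma(Z_u)=f_{u,j}+\Gamma(Z_u+Z_{u,j})$. Summing over $j$ gives

$$k\,|Y_u+\Gamma(Z_u)|\le W_u+dM_u\le5W_u. \tag{7}$$

Finally, $k|Z_u|\le2\sum_j|Z_{u,j}|$ by the definition of majority. Each symbol has at most one owner, so

$$k\sum_{u\in S}|Z_u|\le2|X|. \tag{8}$$

*Step 3: adding identities.* If $(a,b)\in Z_u$, then more than half of the fingerprints of $u$ have an $a$-transition. By Lemma 3(b), $u\cdot a$ is defined. In particular, if $u_*\in S$ then $Z_{u_*}=\emptyset$.

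For every $u\in S$ and $(a,b)\in Z_u$, add the terms of identity (1) to the combination, modulo 2. Call the result $(X',Y')$. Its value is still $w$.

The only pairs added to or removed from $Y$ belong to states of $S\setminus\{u_*\}$ or to their successors. These states are reachable from $u_0$ within $\ell+1<T$ transitions, so none is $u_*$. Thus the parity is unchanged and the level is at most $\ell+1$.

If $v$ has no owner, then $X'_v=X_v$. Otherwise,

$$X'_v=\sum_{(u,j):\,u\in S,\ h_j(u)=v}(Z_{u,j}+Z_u).$$

By (5) and (6),

$$d|X'|\le4W+2W'.$$

The set $Y'$ is the sum of the sets $\{u\}\times(Y_u+\Gamma(Z_u))$ for $u\in S$, and of the singletons $\{(u\cdot a,b)\}$ for $(a,b)\in Z_u$. By (7) and (8),

$$k|Y'|\le5W+2|X|.$$

Using (4), then (2) and $d=44$, the new cost is at most

$$9(W+W')+2|X|\ \le\ 9|w|+11|X|+18E\ \le\ 9|w|+\frac{d|X|+k|Y|}{4}.$$

This is the required bound. ∎

## Appendix C The Lower Bound

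Fix $K$ and $L$ as in Theorem 6. Since $m$ is large, $36K\le s$.

Let $\mathcal E_\ell$ be the set of equations $w=\rho$ such that $|w|\le K$ and some combination of value $w$ and parity $\rho$ has level at most $\ell$ and cost at most $18K$. These sets increase with $\ell$. Because $K\ge k>d$, every equation of $\mathcal S_1$ belongs to $\mathcal E_0$.

An assignment $\sigma$ to a set of at most $K$ unknowns is *$\ell$-safe* if it satisfies every equation of $\mathcal E_\ell$ whose unknowns all lie in its domain. Restrictions of an $\ell$-safe assignment are $\ell$-safe.

**Lemma 12.** *If $\ell+L+3<T$, then the empty assignment is $\ell$-safe.*

**Proof.** We must show that $0=1$ is not in $\mathcal E_\ell$. Take a combination with value 0, level at most $\ell$ and cost at most $18K$. Apply Lemma 7 to it $L+3$ times. The cost falls to at most $18K/4^{L+3}<1$, so the resulting combination is empty. Its parity is 0, and Lemma 7 preserves parity. ∎

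**Lemma 13.** *Let $\ell+L<T$ and $U'\subseteq U$, with $|U|\le K$. Every $(\ell+L)$-safe assignment to $U'$ extends to an $\ell$-safe assignment to $U$.*

**Proof.** Suppose two equations over $U$ belong to $\mathcal E_i$, where $i+1<T$. The sum of their combinations has cost at most $36K\le s$. Lemma 7 reduces this cost to at most $9K+9K$. So the sum of the two equations belongs to $\mathcal E_{i+1}$.

Let $\mathcal V$ be the linear span of the equations of $\mathcal E_\ell$ over $U$. Its dimension is at most $K+1$, so each member is a sum of at most $K+1$ such equations. Adding them along a binary tree of depth $L$ shows that $\mathcal V\subseteq\mathcal E_{\ell+L}$.

Let $\sigma$ be an $(\ell+L)$-safe assignment to $U'$. Suppose that $\mathcal V$, together with the equations $y=\sigma(y)$ for $y\in U'$, has no solution. Then some member of $\mathcal V$, added to some of the latter equations, gives $0=1$. That member involves only unknowns of $U'$ and is violated by $\sigma$, which contradicts safety. Hence a solution exists, and it is the required extension. ∎

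**Proof of Theorem 6.** For a tuple $\bar a$ of constants, let $U(\bar a)$ be the set of names of its bit constants. Given an assignment $\sigma$ defined on $U(\bar a)$, obtain $\bar a^\sigma$ by replacing each $\langle y,\alpha\rangle$ with $\langle y,\alpha+\sigma(y)\rangle$.

Write $\mathrm{rec}^\rho_t$ for the records of a given program on $F_\rho$. We prove the following by induction on $t\le m^c/L$:

$$
\text{if }\sigma\text{ is a }(tL)\text{-safe assignment to }U(\bar a),\text{ then }\ \mathrm{rec}^0_t(\bar a)=\mathrm{rec}^1_t(\bar a^\sigma). \tag{9}
$$

Let $t=0$. The replacement preserves names and equalities, and it fixes plain constants. Any fact involving bit constants comes from one equation of the system. If its arguments lie in $\bar a$, then $\sigma$ is defined on all unknowns of that equation and satisfies its version in $\mathcal S_1$. Adding $\sigma$ therefore maps the solutions of the version in $\mathcal S_0$ bijectively to those of the version in $\mathcal S_1$. The same argument applies to facts of $F_1$ with arguments in $\bar a^\sigma$. So the initial records agree.

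Now let $\sigma$ be $((t+1)L)$-safe, with $t+1\le m^c/L$. It is also $(tL)$-safe, so the records of $\bar a$ and $\bar a^\sigma$ agree at round $t$.

For each tuple $\bar n$ of $K-|\bar a|$ names, Lemma 13 gives a $(tL)$-safe extension $\sigma_{\bar n}$ of $\sigma$ to the unknowns in $\bar n$. Map each $\bar b\in C^{K-|\bar a|}$ with names $\bar n$ to $\bar b^{\sigma_{\bar n}}$. This is a bijection of $C^{K-|\bar a|}$, since it is an involution on the tuples with any given names.

Apply the induction hypothesis to every tuple formed from entries of $\bar a\bar b$. It shows that the view of $\bar a\bar b$ on $F_0$ equals the view of $\bar a^\sigma\bar b^{\sigma_{\bar n}}$ on $F_1$. Thus $f_t$ receives the same record and the same multiset on both inputs. This proves (9).

For $t\le m^c/L$ and large $m$, we have $tL+L+3<T$. By Lemma 12, the empty assignment is $(tL)$-safe. By (9), the record of the empty tuple is the same on $F_0$ and $F_1$ in each of these rounds. ∎

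## Appendix D Direct Evaluation and Consequences

**Proof of Proposition 5.** There are $\Theta(m^5)$ forms $\varphi(v,a,b)$, and each contributes $2^d$ facts. The other facts number $O(m)$. The two sets differ only in their $final$ facts, of which each has $2^{k-1}$, over the same constants.

Let $u_0,\dots,u_T=u_*$ be the run of the counter. If $u_t=(x,g)$, then $g$ is a prefix of $x$. Define the control tuple

$$z_t=\big(\kappa(g),\ x_{|g|+1},\dots,x_c,\ \#,\ g^+\big).$$

These tuples are distinct, and $z_0$ is the argument of the $start$ fact. For $t<T$, the second entry of $z_t$ is the letter that leads from $u_t$ to $u_{t+1}$. Exactly one $next$ fact matches $z_t$, and with it the head of $r_2$ has control tuple $z_{t+1}$. No $next$ fact matches $z_T$.

We claim that the $p$ conclusions first derived in application $t+1$ are exactly

$$p\big(z_t,\ \langle y(h_j(u_t),b),\alpha_j\rangle_{j=1}^k\big),\qquad b\text{ a track},\quad \textstyle\sum_j\alpha_j=0.$$

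For $t=0$ this follows from $r_1$. In an applicable instance of $r_2$, all $d$ premises for $p$ have the same control tuple $z_t$. The $step$ facts and Lemma 3(a) then force the conclusion to lie over the fingerprints of $u_{t+1}$, on a single track. Its bit vector is the sum of $d$ vectors of even parity. Conversely, every vector of even parity is such a sum. This proves the claim by induction.

Hence $goal$ follows from $F_0$ within $T+2$ applications. It does not follow from $F_1$, whose $final$ facts have odd parity. For each $t$ and each track, only $O(1)$ rule instances are applicable. The total is $O(Tm)=O(m^{c+1})$. ∎

**Proof of Corollary 8.** Choose $c\ge4$ with $c+1>1/\varepsilon$, and take $R=R_c$, the facts $F_0$ and $\delta=1/(60c)$. Then $M=O(m^{c+1})$, and $N^\delta\le m^{1/(10c)}$ for large $m$. A correct program answers differently on $F_0$ and $F_1$. By Theorem 6, it needs $\Omega(m^c/\log m)$ rounds on $F_0$. This exceeds $M^{1-\varepsilon}$ for large $m$. ∎

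**Proof of Corollary 9.** Choose $c>5\gamma$. The query asks whether $goal$ is derived within $N^\gamma$ simultaneous applications of $R_c$. A program of fixed width can count the facts and then apply the rules that many times. This takes $O(N^\gamma)$ rounds.

Given a large $N$, let $m$ be the largest power of two for which $T+2\le N^\gamma$. Then $m^c=\Theta(N^\gamma)$ and $m^5=o(N)$. Pad $F_0$ and $F_1$ to size $N$, using an unused unary predicate on fresh plain constants. The query separates the padded sets by Proposition 5. For any fixed width, Theorem 6 gives a bound of $\Omega(N^\gamma)$ rounds. ∎

**Proof of Corollary 10.** Form a graph from $F_\rho$ as follows. It has a vertex for each constant, all of one colour. It also has a vertex $(f,i)$ for each fact $f$ and argument position $i$, coloured by the predicate and the position. Join $(f,i)$ to the $i$th argument of $f$ and to the other vertices of $f$. Both graphs have the same number $n=\Theta(m^5)$ of vertices, and $O(n)$ edges.

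Each fact predicate is definable in the graph with two additional variables. By reusing variables, the statement that $goal$ is derived within $T+2$ applications is a first-order sentence with $O(c)$ variables. This sentence separates the graphs. Graphs separated by a sentence with $j+1$ variables are distinguished by $j$-dimensional WL (Cai, Fürer and Immerman 1992). This gives $k'=O(c)$.

For the lower bound, note that a vertex is specified by its colour and at most $k$ constants. A relational program of width $(K+1)k$ can therefore store the WL colour of each $K$-tuple of vertices in the record of the corresponding tuple of constants.

A WL round refines this colour by a multiset indexed by one further vertex. The views of the program contain all entries of that multiset. Each entry is repeated a power of $|C|$ times, where the exponent is determined by the arities involved, and the repetitions can be divided out. So one WL round takes one round of the program, and collecting the final colours takes one more.

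For $K\le n^{1/(60c)}$ and large $m$, we have $(K+1)k\le m^{1/(10c)}$. Theorem 6 now gives $\Omega(m^c/\log K)=\Omega(n^{c/5}/\log K)$ rounds. ∎
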